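\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\ren}{\mathbb R^N}
\newcommand{\A}{\mathcal A}
\newcommand{\ve}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Sharp Stability of the Fractional Faber--Krahn\\ and Isocapacitary Inequalities\\ via Comparison of Concentrations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the deficit in the Faber--Krahn inequality for the fractional Laplacian $(-\Delta)^s$ controls the square of the Fraenkel asymmetry of the domain. The exponent $2$ is optimal, and it replaces the exponent $3/s$ obtained by Brasco, Cinti and Vita. The result holds for all $0<s<1$ and $N\ge2$, for the fractional $p$-Laplacian with any $1<p<\infty$, and for every subcritical Sobolev constant, torsional rigidity included. We also obtain the optimal exponent in the fractional isocapacitary inequality. The proofs rest on a comparison of mass concentrations with a remainder term and use no free boundary regularity.
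\end{abstract}

\section{Introduction}

Symmetrization is the classical way of proving that the ball is optimal in a variational problem with prescribed volume, see \cite{Bandle,LL}. Once this is known, one asks how close to a ball an almost optimal set must be. The distance is usually measured by the Fraenkel asymmetry
\[
\A(\Omega)=\min\Big\{\frac{|\Omega\,\triangle\, B|}{|\Omega|}:\ B\ \text{a ball},\ |B|=|\Omega|\Big\}.
\]
The model result is due to Fusco, Maggi and Pratelli \cite{FMP}: the isoperimetric deficit controls $\A(\Omega)^2$.

\medskip
\noindent{\sc Stability for local operators.} Quantitative Faber--Krahn inequalities for the Laplacian go back to Melas \cite{Melas} and to Hansen and Nadirashvili \cite{HN}. Their arguments, and later ones such as \cite{FMP2}, transfer the asymmetry of $\Omega$ to the level sets of the eigenfunction that lie near the boundary. This step loses a power of $\A(\Omega)$. The optimal exponent $2$ was reached by Brasco, De Philippis and Velichkov \cite{BDV}, by means of a selection principle and the regularity theory of free boundaries. Their strategy was extended to the $p$-Laplacian in \cite{FZ}, and to capacities in \cite{DMM,Muk}.

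\medskip
\noindent{\sc Fractional operators.} Throughout the paper $N\ge2$, $0<s<1$, $1<p<\infty$, and
\[
[u]^p=\iint_{\ren\times\ren}\frac{|u(x)-u(y)|^p}{|x-y|^{N+sp}}\,dx\,dy .
\]
Let $1\le q<\infty$ be subcritical, which means that $\gamma:=p/q-1+sp/N>0$. For a measurable set $\Omega$ with $0<|\Omega|<\infty$ we put
\[
\lambda(\Omega)=\inf\big\{[u]^p:\ u\in W^{s,p}(\ren),\ u=0\ \text{a.e. outside }\Omega,\ \|u\|_q=1\big\}.
\]
If $sp<N$ we also put $p^*=Np/(N-sp)$, $X=\{u\in L^{p^*}(\ren):[u]<\infty\}$ and
\[
\capa(\Omega)=\inf\big\{[u]^p:\ u\in X,\ u\ge1\ \text{a.e. in }\Omega\big\}.
\]
Take $p=2$. Up to normalization, $\lambda$ is the first Dirichlet eigenvalue of $(-\Delta)^s$ if $q=2$, and the reciprocal of the torsional rigidity if $q=1$, while $\capa$ corresponds to the Riesz capacity. Balls minimize $\lambda$ and $\capa$ at fixed volume, see \cite{AL,BLP,Wat}.

The stability of these inequalities was studied for $p=2$ by Brasco, Cinti and Vita \cite{BCV} for $\lambda$, and by Cinti, Ognibene and Ruffini \cite{COR} for the capacity. Both papers apply the level set method to the Caffarelli--Silvestre extension and obtain the remainder $\A(\Omega)^{3/s}$, leaving open the optimal exponent. The exponent $2$ is known for the fractional perimeter, which is the case $p=1$, see \cite{F5}. We know of no earlier proof of the optimal exponent for $p>1$. Stability of the nonlocal P\'olya--Szeg\H o and Faber--Krahn inequalities is also the subject of the very recent preprint \cite{Pre}, whose statements we have not been able to compare with ours.

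\medskip
\noindent{\sc Approach by comparison of concentrations.} Our starting point is the method of V\'azquez and Volzone \cite{VV}, which builds on \cite{V82,DV}. They replace a nonlocal problem by auxiliary local elliptic ones, through implicit time discretization and extension. They then compare the solution $U$ with the solution $V$ of the symmetrized problem by means of the function
\[
Z(m)=\int_0^m(V^*-U^*),
\]
which obeys a \emph{linear} differential inequality.

This linearity is what we need. If the isoperimetric deficit of the level sets of $U$ is kept as a source term in the inequality, then both that deficit and $Z$ are bounded by the first power of the energy deficit, and no exponent is lost. The extension is not available for $p\ne2$, so our auxiliary problem is a single implicit step of the heat equation.

\medskip
\noindent{\sc Organization of the paper and main results.} Section \ref{sec.prelim} collects the facts on symmetrization that we use.

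\noindent$\bullet$ In Section \ref{sec.ell} we prove the comparison of concentrations with a remainder, and deduce a stability estimate for the Riesz rearrangement inequality.

\noindent$\bullet$ In Section \ref{sec.PS} we show that if $[u]^p-[u^\#]^p$ is of size $\delta$, then the level sets of $u$ are on average within $\sqrt\delta$ of \emph{concentric} balls.

\noindent$\bullet$ Section \ref{sec.FK} contains the first main result, Theorem \ref{thm.FK}. If $B$ is a ball with $|B|=|\Omega|$, then
\[
\lambda(\Omega)\ge\lambda(B)\big(1+c\,\A(\Omega)^2\big),\qquad c=c(N,s,p,q)>0 .
\]
To pass from the average level set to $\Omega$ itself without loss, we apply the plain Faber--Krahn inequality to the two functions $\max(u,u^\#)$ and $\min(u,u^\#)$.

\noindent$\bullet$ Section \ref{sec.cap} contains the second main result, Theorem \ref{thm.cap}:
\[
\capa(\Omega)\ge\capa(B)\big(1+c\,\A(\Omega)^2\big),\qquad c=c(N,s,p)>0 .
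\]

\noindent$\bullet$ In Section \ref{sec.opt} we check that neither exponent can be lowered. A last section contains comments and open problems.

For open, respectively compact, sets one often defines $\lambda$ and $\capa$ with test functions in $C_c^\infty$. This can only increase both quantities, and it does not change them for balls (symmetrize, truncate, dilate and mollify). Our results therefore hold with those definitions too.

\section{Preliminaries on symmetrization}\label{sec.prelim}

Let $f\ge0$ have superlevel sets of finite measure. We denote by $f^*(m)$, $m>0$, its decreasing rearrangement, and by $f^\#(x)=f^*(\omega_N|x|^N)$ its spherical rearrangement. We write $E^\#$ for the ball centred at the origin with the measure of $E$, and $I(m)=N\omega_N^{1/N}m^{1-1/N}$ for the perimeter of a ball of measure $m$. The following results will be used without proof.

\smallskip
\noindent$\bullet$ {\sl Riesz inequality} \cite{LL}. If $\kappa\ge0$ is radial, nonincreasing and integrable, and $E,F$ have finite measure, then
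\begin{equation}\label{riesz}
D_\kappa(E,F):=\int_{F^\#}\kappa*\chi_{E^\#}-\int_F\kappa*\chi_E\ \ge0 .
\end{equation}
The quantity $D_\kappa$ is symmetric in $E,F$, and it is unchanged when both sets are translated by the same vector.

\smallskip
\noindent$\bullet$ {\sl Quantitative isoperimetric inequality} \cite{FMP}. If $0<|H|<\infty$ and $P(H)$ is the perimeter of $H$, then
\begin{equation}\label{fmp}
\A(H)^2\le C(N)\Big(\frac{P(H)}{I(|H|)}-1\Big).
\end{equation}

\noindent$\bullet$ {\sl Sobolev inequalities} \cite{DPV,BGV}. If $1\le r<\infty$ and $1/r>1/p-s/N$, then $\|w\|_r\le C[w]$ for all $w\in W^{s,p}(\ren)$ vanishing outside a set of measure $1$. Bounded subsets of $W^{s,p}(\ren)$ are precompact in $L^p_{loc}$. If $sp<N$, then $\|w\|_{p^*}\le C[w]$ on $X$, and $(X,[\,\cdot\,])$ is a uniformly convex Banach space.

\subsection{Mass concentration}

For nonnegative $f,g\in L^1(\ren)$ we write $f\prec g$ if $\int_0^mf^*\le\int_0^mg^*$ for every $m>0$. By the layer cake formula, this implies
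\begin{equation}\label{conc}
\int_0^\infty f^*\varphi\,dm\le\int_0^\infty g^*\varphi\,dm\qquad\text{for all nonincreasing }\varphi\ge0 .
\end{equation}
Since $\int_0^mf^*=\sup_{|F|=m}\int_Ff$, inequality \eqref{riesz} says that $\kappa*\chi_E\prec\kappa*\chi_{E^\#}$.

\subsection{Two properties of the seminorm}

For $a,b\ge0$ we have $|a-b|^p=p(p-1)\iint(\tau-\sigma)^{p-2}d\sigma\,d\tau$, the integral being taken over $\min(a,b)\le\sigma<\tau<\max(a,b)$. Let $u\ge0$, and assume that $E_t=\{u>t\}$ has finite measure for $t>0$. For $\kappa$ as in \eqref{riesz}, Tonelli's theorem gives
\begin{multline}\label{layers}
\iint|u(x)-u(y)|^p\kappa(x-y)\,dx\,dy\\
=2p(p-1)\iint_{0<\sigma<\tau}(\tau-\sigma)^{p-2}\Big(\|\kappa\|_1|E_\tau|-\int_{E_\tau}\kappa*\chi_{E_\sigma}\Big)d\sigma\,d\tau .
\end{multline}
By \eqref{riesz}, the left-hand side does not increase when $u$ is replaced by $u^\#$. By monotone convergence, the same is true for radial nonincreasing kernels that are integrable only away from the origin. In particular $[u^\#]\le[u]$. This argument is known from \cite{AL,FS}.

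The second property is the classical lattice inequality
\begin{equation}\label{lattice}
[\max(u,w)]^p+[\min(u,w)]^p\le[u]^p+[w]^p .
\end{equation}
It holds for the integrands. There is equality if $u-w$ has the same sign at $x$ and $y$. Otherwise the two increments on the left lie between the two on the right and have the same sum, so convexity applies.

\section{Elliptic comparison with a remainder}\label{sec.ell}

In this section we fix $0<m_0\le1$ and $m_1\ge2$. The positive constants $c,C$ depend only on $N,m_0,m_1$.

\subsection{The auxiliary problem}

Let $G_T(x)=(4\pi T)^{-N/2}e^{-|x|^2/4T}$, and define
\[
j=\int_0^\infty e^{-t}G_{1+t}\,dt,\qquad k=j*j=\int_0^\infty te^{-t}G_{2+t}\,dt .
\]
Both kernels are smooth, bounded, radially decreasing and of integral $1$. Moreover $j-\Delta j=G_1$. Hence, if $0<|E|<\infty$, the functions $U=j*\chi_E$ and $V=j*\chi_{E^\#}$ are smooth and positive, tend to zero at infinity, and solve
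\begin{equation}\label{ell}
U-\Delta U=G_1*\chi_E,\qquad V-\Delta V=G_1*\chi_{E^\#}\qquad\text{in }\ren .
\end{equation}

\begin{lemma}\label{lem.slope}
Let $\kappa\in\{j,k\}$, let $B$ be a ball centred at the origin, and put $\psi=\kappa*\chi_B$. Then $\psi$ is radially decreasing. If $m_0\le|B|\le m_1$, then $-(\psi^*)'\ge c$ on $(0,2m_1]$.
\end{lemma}

\begin{proof}
Let $\rho$ be the radius of $B$. By the divergence theorem,
\[
-\partial_r(G_T*\chi_B)(re_1)=(4\pi T)^{-N/2}e^{-(r^2+\rho^2)/4T}\int_{\partial B}\sinh\Big(\frac{ry_1}{2T}\Big)\frac{y_1}{\rho}\,dS(y).
\]
This is positive for $r>0$. It is at least $cr$ when $2\le T\le3$, $m_0\le|B|\le m_1$ and $\omega_Nr^N\le2m_1$. Averaging in $T$ gives $-\psi'(r)\ge cr$ in that range. Therefore $-(\psi^*)'(\omega_Nr^N)\ge cr^{2-N}$, which is bounded below since $N\ge2$.
\end{proof}

\subsection{Comparison of concentrations}

With $U,V$ as in \eqref{ell}, we introduce
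\[
Z(m)=\int_0^m(V^*-U^*),\qquad \mu(h)=|\{U>h\}|,\qquad \ve(h)=\frac{P(\{U>h\})^2}{I(\mu(h))^2}-1\ge0 .
\]
By \eqref{riesz} we have $Z\ge0$. Integrals in $h$ are taken over $(0,\max U)$, and integrals in $m$ over $(0,\infty)$.

\begin{theorem}\label{thm.comp}
For every nonnegative $\omega\in C_c^\infty(0,\infty)$,
\begin{align}
\int\omega(\mu(h))\,dh&=\int\big(\omega\,|(V^*)'|+\omega''Z\big)\,dm,\label{c1}\\
\int\ve(h)\,\omega(\mu(h))\,dh&\le\int Z\,\Big(\frac{\omega}{I^2}-\omega''\Big)\,dm,\label{c2}\\
\int Z(\mu(h))\,\omega(\mu(h))\,dh&\le|E|\int\frac{Z\,\omega}{I^2}\,dm .\label{c3}
\end{align}
\end{theorem}

\begin{proof}
By Fubini's theorem the left-hand side of \eqref{c1} equals $\int\omega'U^*dm$. We write $U^*=V^*-Z'$ and integrate by parts to obtain \eqref{c1}.

For the other two statements we follow Talenti's computation \cite{Tal}. Let $B(m)$ be the centred ball of measure $m$, and put
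\[
\Phi(m)=\int_{B(m)}G_1*\chi_{E^\#}-\int_0^mU^* .
\]
Clearly $\Phi\le|E|$. The equation for $V$ shows that $\Phi=I^2|(V^*)'|+Z$.

By Sard's theorem almost every $h$ is a regular value of $U$, and then $\{U>h\}$ is a smooth bounded set. Equation \eqref{ell} and inequality \eqref{riesz} give
\[
\int_{\{U=h\}}|\nabla U|\,dS=\int_{\{U>h\}}(G_1*\chi_E-U)\le\Phi(\mu(h)).
\]
By the coarea formula, $\int_{\{U=h\}}|\nabla U|^{-1}dS\le-\mu'(h)$ for a.e.\ $h$. The Cauchy--Schwarz inequality then yields
\[
1+\ve(h)\le\frac{\Phi(\mu(h))}{I(\mu(h))^2}\,(-\mu'(h))\qquad\text{for a.e. }h .
\]
Let $g\ge0$ be continuous with compact support in $(0,\infty)$. Multiply by $g(\mu(h))$ and integrate. Since $\mu$ is monotone, we get
\[
\int(1+\ve(h))\,g(\mu(h))\,dh\le\int\frac{g\,\Phi}{I^2}\,dm .
\]
The choice $g=\omega$, after subtracting \eqref{c1}, gives \eqref{c2}. The choice $g=Z\omega$ gives \eqref{c3}.
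\end{proof}

\noindent{\bf Remark.} Formula \eqref{c2} is a weak form of the linear inequality $-Z''+Z/I^2\ge0$, with the isoperimetric deficit kept on the right-hand side. Quantitative versions of Talenti's comparison, of a different form, appear in \cite{ABMP}.

\subsection{Stability of the Riesz inequality}

The next lemma transfers closeness to a ball from one set to another, \emph{with the same centre}.

\begin{lemma}\label{lem.transfer}
Let $\kappa\in\{j,k\}$, $m_0\le|E|\le m_1$ and $|F|\le m_1$. Then
\[
|F\triangle F^\#|^2\le C\big(D_\kappa(E,F)+|E\triangle E^\#|^2\big).
\]
\end{lemma}

\begin{proof}
Put $e=\chi_{E^\#}-\chi_E$, $f=\chi_{F^\#}-\chi_F$ and $\psi=\kappa*\chi_{E^\#}$. Then
\[
D_\kappa(E,F)=\int f\psi+\int e\,(\kappa*\chi_{F^\#})-\int e\,(\kappa*f).
\]
The second integral is nonnegative, because $\kappa*\chi_{F^\#}$ is radially decreasing. The third is at most $\|\kappa\|_\infty\|e\|_1\|f\|_1$ in absolute value. For the first, let $n=|F|$ and $\eta=|F\setminus F^\#|=\|f\|_1/2\le n$. By Lemma \ref{lem.slope},
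\[
\int f\psi=\int_{F^\#\setminus F}\psi-\int_{F\setminus F^\#}\psi\ge\int_{n-\eta}^n\psi^*-\int_n^{n+\eta}\psi^*\ge c\,\eta^2 .
\]
Young's inequality ends the proof.
\end{proof}

\begin{theorem}\label{thm.riesz}
If $|E|,|F|\in[m_0,m_1]$, then $\A(E)^2\le C\,D_k(E,F)$.
\end{theorem}

\begin{proof}
Write $D=D_k(E,F)$. Since $\A\le2$, we may assume that $D$ is small. Let $U,V,Z$ be associated with $E$ as above, and put $\widetilde U=j*\chi_F$, $\widetilde V=j*\chi_{F^\#}$.

(i) We first estimate $Z$. By the Hardy--Littlewood inequality and \eqref{conc},
\[
\int U\widetilde U\le\int U^*\widetilde U^*\le\int U^*\widetilde V^* .
\]
Since $k=j*j$, it follows that
\[
D=\int V\widetilde V-\int U\widetilde U\ge\int(V^*-U^*)\widetilde V^*\,dm=\int Z\,|(\widetilde V^*)'|\,dm .
\]
There are no boundary terms, because $Z(0)=0$, $Z\le|E|$ and $\widetilde V^*(\infty)=0$. Now $Z\ge0$, so Lemma \ref{lem.slope} gives $\int_0^2Z\,dm\le CD$.

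(ii) Next we find a good level set of $U$. Fix $\omega\in C_c^\infty(1,2)$ with $\omega\ge0$ and $\int\omega=1$. By \eqref{c1} and Lemma \ref{lem.slope}, the measure $\omega(\mu(h))\,dh$ has mass at least $c-CD\ge c/2$. By \eqref{c2} and \eqref{c3}, the integral of $\ve(h)+Z(\mu(h))$ with respect to this measure is at most $CD$. Hence there is a regular value $h$ such that $H=\{U>h\}$ satisfies
\[
1<|H|<2,\qquad \ve(h)\le CD,\qquad Z(|H|)\le CD .
\]

(iii) By \eqref{fmp}, we can choose the origin so that $|H\triangle H^\#|^2\le CD$. Since $H$ is a superlevel set of $U$,
\[
D_j(H,E)=\int_{H^\#}V-\int_HU=Z(|H|)\le CD .
\]
Lemma \ref{lem.transfer}, applied to the pair $(H,E)$, gives $|E\triangle E^\#|^2\le CD$.
\end{proof}

\noindent{\bf Remark.} Sharp stability for the Riesz inequality was first proved, by a different method, by Christ \cite{Christ}; see also \cite{FL,YY}. Theorem \ref{thm.riesz} could be deduced from his result as well. The proof above needs only \eqref{fmp}.

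\section{Stability of the level sets}\label{sec.PS}

We now return to the nonlocal energy.

\begin{theorem}\label{thm.PS}
Let $m_0,m_1$ be as in Section \ref{sec.ell}, and let $a\ge0$, $\ell>0$, $L\ge a+4\ell$. Let $0\le u\le L$ satisfy $[u]<\infty$, and suppose that the sets $E_t=\{u>t\}$ have finite measure for $t>0$, with
\[
|E_t|\le m_1\quad\text{for }t>a,\qquad |E_t|\ge m_0\quad\text{for }t<a+4\ell .
\]
Then, after a translation of $u$,
\[
\int_a^L|E_t\triangle E_t^\#|^2\,dt\le C\big([u]^p-[u^\#]^p\big),
\]
where $C$ depends only on $N,s,p,m_0,m_1,\ell,L$.
\end{theorem}

\begin{proof}
Put $\Theta=[u]^p-[u^\#]^p$ and $e(t)=|E_t\triangle E_t^\#|$.

(i) The function $r^{N+sp+1}|k'(r)|$ is bounded, as is seen from the formula defining $k$. So for a small $\eta=\eta(N,s,p)>0$ the kernel $|x|^{-N-sp}-\eta k(x)$ is radially nonincreasing and nonnegative. Its contribution to $\Theta$ is therefore nonnegative. Applying \eqref{layers} to the remaining part $\eta k$, we find
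\[
2\eta\,p(p-1)\iint_{0<\sigma<\tau}(\tau-\sigma)^{p-2}D_k(E_\sigma,E_\tau)\,d\sigma\,d\tau\le\Theta .
\]
The integrand is nonnegative, and the weight is bounded below when $\ell\le\tau-\sigma\le L$. Thus
\begin{equation}\label{pairs}
\iint_{a<\sigma,\ \sigma+\ell<\tau<L}D_k(E_\sigma,E_\tau)\,d\sigma\,d\tau\le C\Theta .
\end{equation}

(ii) By \eqref{pairs} there is $\sigma_0\in(a,a+\ell)$ with
\[
\int_{a+2\ell}^LD_k(E_{\sigma_0},E_\tau)\,d\tau\le C\Theta .
\]
In particular $D_k(E_{\sigma_0},E_{\tau_0})\le C\Theta$ for some $\tau_0\in(a+2\ell,a+4\ell)$. By Theorem \ref{thm.riesz} we can translate $u$ so that $e(\sigma_0)^2\le C\Theta$. The translation is fixed from now on. Lemma \ref{lem.transfer} for the pairs $(E_{\sigma_0},E_\tau)$ gives
\[
\int_{a+2\ell}^Le(\tau)^2\,d\tau\le C\Theta .
\]

(iii) Let $a<\sigma<a+2\ell$ and $a+3\ell<\tau<a+4\ell$. Lemma \ref{lem.transfer} for the pair $(E_\tau,E_\sigma)$ gives $e(\sigma)^2\le C(D_k(E_\sigma,E_\tau)+e(\tau)^2)$. We integrate in both variables and use \eqref{pairs} and step (ii). This gives $\int_a^{a+2\ell}e(\sigma)^2d\sigma\le C\Theta$.
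\end{proof}

\section{The sharp Faber--Krahn inequality}\label{sec.FK}

In this section constants depend only on $N,s,p,q$. Let $S\in(0,\infty)$ be the value of $\lambda$ on a ball of measure $1$. Symmetrization and scaling give the Faber--Krahn inequality
\begin{equation}\label{FK}
[w]^p\ge S\,m^{-\gamma}\|w\|_q^p
\end{equation}
for every $w\in W^{s,p}(\ren)$ that vanishes outside a set of measure $m$.

\subsection{A uniform bound for minimizers}

The following fact is standard. We include the proof because $\Omega$ is only measurable.

\begin{lemma}\label{lem.bdd}
If $|\Omega|=1$ and $\lambda(\Omega)\le2S$, then $\lambda(\Omega)$ is attained by a function $u$ with $\|u\|_q=1$ and $0\le u\le L$, where $L=L(N,s,p,q)\ge1$.
\end{lemma}

\begin{proof}
Fix $r>\max(p,q)$ with $1/r>1/p-s/N$. A nonnegative minimizing sequence is bounded in $W^{s,p}(\ren)$ and in $L^r(\Omega)$. A subsequence converges a.e., hence in $L^q(\Omega)$, and the limit $u$ is a minimizer by Fatou's lemma.

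Testing the Euler--Lagrange equation with $\varphi=(u-t)_+$, $t>0$, we get
\[
c\|\varphi\|_r^p\le[\varphi]^p\le\lambda(\Omega)\int u^{q-1}\varphi\le2S\int_{\{u>t\}}u^q .
\]
Let $t_n=L(1-2^{-n})$ and $Y_n=\int(u-t_n)_+^r$. On $\{u>t_{n+1}\}$ we have $L/2\le u\le2^{n+1}(u-t_n)$. Therefore
\[
Y_{n+1}\le\big(CL^{q-r}\,2^{nr}\,Y_n\big)^{r/p},\qquad Y_0\le C .
\]
Since $r>p$ and $r>q$, De Giorgi's iteration gives $Y_n\to0$ if $L$ is large enough.
\end{proof}

\subsection{The main estimate}

\begin{theorem}\label{thm.FK}
Let $N\ge2$, $0<s<1$, $1<p<\infty$, and let $1\le q<\infty$ be such that $\gamma=p/q-1+sp/N>0$. There is $c=c(N,s,p,q)>0$ such that, for every measurable $\Omega\subset\ren$ with $0<|\Omega|<\infty$,
\[
|\Omega|^\gamma\lambda(\Omega)\ge S\big(1+c\,\A(\Omega)^2\big).
\]
\end{theorem}

\begin{proof}
By scaling we take $|\Omega|=1$, and we write $\lambda(\Omega)=S(1+\delta)$. Since $\A\le2$, we may assume that $\delta$ is small. Let $u$ be given by Lemma \ref{lem.bdd}, and let $E_t=\{u>t\}$.

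(i) {\sl The function is close to its rearrangement.} By \eqref{FK}, $[u]^p-[u^\#]^p\le S\delta$. All the sets $E_t$ have measure at most $1$. From $1=\int u^q\le2^{-q}+L^q|E_{1/2}|$ we get $|E_{1/2}|\ge L^{-q}/2$. So Theorem \ref{thm.PS} applies with $a=0$ and $\ell=1/8$. After translating $u$ and $\Omega$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{alpha}
\alpha:=\int\big(u^q-(u^\#)^q\big)_+=\int_0^Lq\,t^{q-1}|E_t\setminus E_t^\#|\,dt\le C\sqrt\delta .
\end{equation}
In particular, we may assume that $\alpha<1$.

(ii) {\sl The set is close to the ball.} Let $\nu=|\Omega\setminus\Omega^\#|$, and put
\[
w_+=\max(u,u^\#),\qquad w_-=\min(u,u^\#).
\]
These functions vanish outside $\Omega\cup\Omega^\#$ and $\Omega\cap\Omega^\#$ respectively, and those sets have measures $1+\nu$ and $1-\nu$. Moreover $\int w_\pm^q=1\pm\alpha$, which shows that $\nu<1$. By \eqref{lattice}, the inequality of the means and \eqref{FK},
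\begin{align*}
S(1+\delta)&\ge\tfrac12\big([u]^p+[u^\#]^p\big)\ge\big([w_+]^p\,[w_-]^p\big)^{1/2}\\
&\ge S\,(1-\alpha^2)^{p/(2q)}\,(1-\nu^2)^{-\gamma/2}.
\end{align*}
Consequently
\[
1-\nu^2\ge(1-\alpha^2)^{p/(q\gamma)}(1+\delta)^{-2/\gamma}\ge1-C(\alpha^2+\delta).
\]
By \eqref{alpha} we conclude that $\A(\Omega)^2\le4\nu^2\le C\delta$.
\end{proof}

\noindent{\bf Remark.} The same translation works for the set and for the minimizer. Indeed, $\|u-u^\#\|_1=\int_0^L|E_t\triangle E_t^\#|\,dt$, so for small $\delta$ we have proved that
\[
|\Omega\triangle\Omega^\#|+\|u-u^\#\|_1\le C\sqrt\delta .
\]

\section{The sharp isocapacitary inequality}\label{sec.cap}

Here $sp<N$ and $\beta=1-sp/N\in(0,1)$. Constants depend only on $N,s,p$. We write $B_R$ for the centred ball of radius $R$, and $\Lambda=\capa(B_1)$. Symmetrization and scaling give
\begin{equation}\label{isocap}
\capa(\Omega)\ge\Lambda\,(|\Omega|/|B_1|)^\beta .
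\end{equation}
In Section \ref{sec.FK} the gain $\nu^2$ came from the convexity of $m\mapsto m^{-\gamma}$. Now the function $m\mapsto m^\beta$ is concave, so the same step produces a loss of order $\nu^2$. We will absorb it by using the steepness of the capacitary potential at the boundary of the ball.

\subsection{The potential of the ball}

By uniform convexity, $\capa(B_1)$ has a unique minimizer $v$. Truncation and symmetrization show that $0\le v\le1$, that $v=1$ in $B_1$, and that $v$ is radially nonincreasing. The minimizer for $B_R$ is $v_R=v(\cdot/R)$. For a function $0\le w\le1$ we use the notation
\[
\overline w=(1-w)^{p/2}.
\]

\begin{lemma}\label{lem.layer}
Let $1\le R\le2$ and $0<d\le1$. If $w\in X$, $0\le w\le1$ and $w=1$ in $B_R$, then
\[
\int_{B_{R+d}}|\overline w-\overline{v_R}|\le C\,d^{(1+sp)/2}\big([w]^p-\Lambda R^{N-sp}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $Q(a,b)=|a|^p-|b|^p-p|b|^{p-2}b\,(a-b)\ge0$. The first variation of the energy at $v_R$ vanishes in the direction $w-v_R$, so
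\[
[w]^p-\Lambda R^{N-sp}=\iint\frac{Q\big(w(x)-w(y),\,v_R(x)-v_R(y)\big)}{|x-y|^{N+sp}}\,dx\,dy .
\]
For $a,b\ge0$ we have $Q(a,b)\ge c\,(a^{p/2}-b^{p/2})^2$. Indeed, the quotient of the two expressions is homogeneous of degree zero, and it extends to a positive continuous function on the segment $a+b=1$.

We keep only the pairs with $x\in B_R$ and $y\in B_{R+d}\setminus B_R$. For such $y$ we have $\int_{B_R}|x-y|^{-N-sp}dx\ge cd^{-sp}$. Hence
\[
\int_{B_{R+d}\setminus B_R}(\overline w-\overline{v_R})^2\le Cd^{sp}\big([w]^p-\Lambda R^{N-sp}\big).
\]
The shell has measure at most $Cd$, and $\overline w=\overline{v_R}=0$ in $B_R$. The Cauchy--Schwarz inequality gives the result.
\end{proof}

We also need a weak form of Hopf's lemma.

\begin{lemma}\label{lem.hopf}
We have $\overline v(r)>0$ for $r>1$, and
\[
\limsup_{d\to0^+}\ d^{-(1+sp)/2}\,\overline v(1+d)=\infty .
\]
\end{lemma}

\begin{proof}
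Put $f=1-v$.

(i) If $v(1+d)>0$, the function $\min(1,v/v(1+d))$ is admissible for $B_{1+d}$. This gives $(1+d)^{N-sp}\le v(1+d)^{-p}$. In all cases, therefore,
\begin{equation}\label{linear}
f(1+d)\ge c_0d\qquad\text{for }0<d\le1,
\end{equation}
which proves the first claim.

(ii) Suppose that the second claim fails. Then $f(1+d)\le Md^\theta$ for some $M$ and all small $d$, where $\theta=s+1/p$. By \eqref{linear} we must have $\theta\le1$. In the rest of this proof constants may depend on $M$.

Let $0\le\zeta\le1$ be a radial cutoff with $|\nabla\zeta|\le1/d$, supported in $\{1\le|x|\le1+3d\}$ and equal to $1$ on $\Sigma=\{1+d\le|x|\le1+2d\}$. Splitting the integral at $|x-y|=d$ shows that $[\zeta]^p\le Cd^{1-sp}$. Put $\epsilon=M(3d)^\theta$, so that $f\le\epsilon$ on the support of $\zeta$, and let $g=\max(f,2\epsilon\zeta)$. The function $1-g$ is admissible for $B_1$, hence $[f]\le[g]$.

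For all $x,y$ we have
\[
|g(x)-g(y)|^p\le|f(x)-f(y)|^p+(2\epsilon)^p|\zeta(x)-\zeta(y)|^p .
\]
If $x\in\Sigma$ and $f(y)\ge4\epsilon$, we have the better bound
\[
|f(x)-f(y)|^p-|g(x)-g(y)|^p\ge(f(y)-\epsilon)^p-(f(y)-2\epsilon)^p\ge c\,\epsilon f(y)^{p-1}.
\]
Integrating, we deduce that
\[
\epsilon\int_{\{f\ge4\epsilon\}}f(y)^{p-1}\int_\Sigma\frac{dx}{|x-y|^{N+sp}}\,dy\le C\epsilon^pd^{1-sp}.
\]
Consider the points with $|y|=1+t$ and $4\epsilon/c_0\le t\le1$. By \eqref{linear} they satisfy $f(y)\ge c_0t\ge4\epsilon$, and in particular $t\ge3d$. For them the inner integral is at least $c\,d\,t^{-1-sp}$. Since $sp=p\theta-1$, we arrive at
\[
\int_{4\epsilon/c_0}^1t^{p(1-\theta)-1}\,dt\le C\epsilon^{p-1}d^{-sp}\le C\,d^{1-\theta}.
\]
Now let $d\to0$. If $\theta<1$, the left-hand side has a positive limit and the right-hand side tends to zero. If $\theta=1$, the left-hand side diverges and the right-hand side is bounded. Both cases are impossible.
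\end{proof}

\subsection{The main estimate}

\begin{theorem}\label{thm.cap}
Let $N\ge2$, $0<s<1$, $1<p<\infty$ and $sp<N$. There is $c=c(N,s,p)>0$ such that, for every measurable $\Omega\subset\ren$ with $0<|\Omega|<\infty$,
\[
\capa(\Omega)\ge\Lambda\,(|\Omega|/|B_1|)^\beta\,\big(1+c\,\A(\Omega)^2\big).
\]
\end{theorem}

\begin{proof}
We take $|\Omega|=|B_1|$. Let $u\in X$ satisfy $0\le u\le1$ and $u=1$ in $\Omega$, and write $[u]^p=\Lambda(1+\delta)$. It is enough to prove that $\A(\Omega)^2\le C\delta$ when $\delta$ is small. Since $u^\#=1$ in $B_1$, both $[u]^p-[u^\#]^p$ and $[u^\#]^p-\Lambda$ lie in $[0,\Lambda\delta]$.

(i) {\sl Choice of the centre.} Let $E_t=\{u>t\}$. By the Sobolev inequality there is a constant $m_1\ge\max(2,|B_2|)$ with $|E_{1/2}|\le m_1$. Put
\[
a=\inf\{t>0:|E_t|\le m_1\}\le1/2 .
\]
We have $|E_t|\ge|B_1|$ for $t<1$, so Theorem \ref{thm.PS} applies with $\ell=1/8$ and $L=1$. After a translation,
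\begin{equation}\label{lev}
\int_a^1|E_t\triangle E_t^\#|^2\,dt\le C\delta .
\end{equation}
Define
\[
\nu=|\Omega\setminus B_1|/|B_1|,\qquad R=(1+\nu)^{1/N}<2,\qquad w=\big(\max(u,u^\#)\big)^\# .
\]
Then $w\ge u^\#$, and $w=1$ in $B_R$.

(ii) {\sl The function $w$ is close to $v$.} The set $\{u^\#\le t<w\}$ has measure $|E_t\setminus E_t^\#|$. For $t<a$ it does not meet $B_2$, because then $|E_t^\#|>|B_2|$. By \eqref{lev} and the Cauchy--Schwarz inequality,
\[
\int_{B_2}\big(\overline{u^\#}-\overline w\big)\le\frac p2\int_a^1(1-t)^{p/2-1}|E_t\setminus E_t^\#|\,dt\le C\sqrt\delta ,
\]
where we have used that $p>1$. Lemma \ref{lem.layer}, with radius $1$ and $d=1$, gives $\int_{B_2}|\overline{u^\#}-\overline v|\le C\sqrt\delta$. Hence
\begin{equation}\label{wv}
\int_{B_2}|\overline w-\overline v|\le C\sqrt\delta .
\end{equation}
In particular $\int_{B_R}\overline v\le C\sqrt\delta$. Since $\overline v(r)>0$ for $r>1$, the number $R-1$ is as small as we wish if $\delta$ is small enough.

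(iii) {\sl The function $w$ is close to $v_R$.} The function $\min(u,u^\#)$ equals $1$ on $\Omega\cap B_1$. By \eqref{lattice} and \eqref{isocap},
\[
[w]^p+\Lambda(1-\nu)^\beta\le2\Lambda(1+\delta).
\]
Also $(1+\nu)^\beta+(1-\nu)^\beta\ge2(1-\nu^2)^{\beta/2}\ge2(1-\nu^2)$. Therefore $[w]^p-\Lambda R^{N-sp}\le2\Lambda(\delta+\nu^2)$. For $0<d\le1$, Lemma \ref{lem.layer} yields
\begin{equation}\label{wvR}
\int_{B_{1+d}}|\overline w-\overline{v_R}|\le C\,d^{(1+sp)/2}\big(\sqrt\delta+\nu\big).
\end{equation}

(iv) {\sl Conclusion.} Put $h=R-1$, so that $h\ge c\nu$, and suppose that $h\le d/2$. For $r\ge1$ we have $\overline{v_R}(r)\le\overline v(r-h)$. Indeed, the left-hand side vanishes if $r<R$, and $r/R\le r-h$ if $r\ge R$. Since $\overline v$ is nondecreasing and vanishes in $B_1$,
\[
\int_{B_{1+d}}(\overline v-\overline{v_R})\ge c\int_1^{1+d}\big(\overline v(r)-\overline v(r-h)\big)\,dr\ge c\,h\,\overline v(1+d/2).
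\]
Together with \eqref{wv} and \eqref{wvR}, this gives
\[
\nu\,\overline v(1+d/2)\le C_1d^{(1+sp)/2}\,\nu+C_1\sqrt\delta ,
\]
with $C_1$ independent of $d$. By Lemma \ref{lem.hopf} we can fix $d=d(N,s,p)\in(0,1]$ such that $\overline v(1+d/2)\ge2C_1d^{(1+sp)/2}$. For this $d$, the condition $h\le d/2$ holds when $\delta$ is small, by step (ii). We conclude that $\A(\Omega)\le2\nu\le C\sqrt\delta$.
\end{proof}

\section{Optimality of the exponent}\label{sec.opt}

\begin{theorem}
Theorems \ref{thm.FK} and \ref{thm.cap} are false if $\A(\Omega)^2$ is replaced by $\A(\Omega)^\vartheta$ with $\vartheta<2$.
\end{theorem}

\begin{proof}
Let $T_\ve=\operatorname{diag}(e^\ve,e^{-\ve},1,\dots,1)$ and $\Omega_\ve=T_\ve B_1$, so that $|\Omega_\ve|=|B_1|$. If $u$ is radial, then so is the function $z\mapsto\int|u(x+z)-u(x)|^pdx$. A change of variables therefore gives
\[
[u\circ T_\ve^{-1}]^p=J(\ve)\,[u]^p,\qquad J(\ve)=\frac1{|\partial B_1|}\int_{\partial B_1}|T_\ve\xi|^{-N-sp}\,dS(\xi).
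\]
The function $J$ is smooth and even, so $J(\ve)=1+O(\ve^2)$. Both $\lambda(B_1)$ and $\capa(B_1)$ can be computed with radial functions. Hence
\[
\lambda(\Omega_\ve)\le J(\ve)\lambda(B_1),\qquad \capa(\Omega_\ve)\le J(\ve)\capa(B_1).
\]
On the other hand, $x\mapsto|\Omega_\ve\cap(x+B_1)|$ is even and log-concave, so it is largest at $x=0$. Thus $\A(\Omega_\ve)=|\Omega_\ve\triangle B_1|/|B_1|\ge c\,\ve$ for small $\ve>0$.
\end{proof}

\section{Comments, extensions and open problems}

-- The zero boundary condition and the obstacle play no role in Sections \ref{sec.ell} and \ref{sec.PS}. The kernel $|x|^{-N-sp}$ enters there only in step (i) of the proof of Theorem \ref{thm.PS}. That theorem therefore holds for every radial kernel, integrable away from the origin, which remains nonnegative and nonincreasing after a small multiple of $k$ is subtracted.

-- Our constants are not uniform as $s\to1$. We use only the part $\eta k$ of the kernel, whose share of the energy vanishes in that limit. So we do not recover the local theorems of \cite{BDV,FZ,DMM,Muk}, whereas the estimate of \cite{BCV}, with exponent $3/s$, is stable as $s\to1$.

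\smallskip
We leave two problems open.

-- Prove Theorems \ref{thm.FK} and \ref{thm.cap} with constants that stay bounded away from zero as $s\to1$. For Theorem \ref{thm.FK} the missing point is a uniform version of \eqref{alpha}, since step (ii) of its proof is already uniform.

-- Treat the case $q=\infty$, $sp>N$, where the quantity $\alpha$ in \eqref{alpha} has no meaning.

\end{document}
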